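\documentclass[11pt,leqno]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{note*}{Note}
\numberwithin{equation}{section}

\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\sd}{\,\triangle\,}
\newcommand{\PN}{{\mathcal P}_N}

\begin{document}
\small

\title{\bf The number of facets needed to approximate a convex set in measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N_{\gamma}(n,\epsilon)$ be the least $N$ such that every convex set in $\R^n$ differs from an intersection of $N$ half-spaces by a set of Gaussian measure at most $\epsilon$. For fixed small $\epsilon$, De, Nadimpalli and Servedio placed $\ln N_{\gamma}(n,\epsilon)$ between $c\sqrt n$ and $Cn\ln n$. We prove that it has the order $n\ln(1/\epsilon)$, uniformly in both parameters. For the corresponding problem on convex bodies and relative volume we show that the order is $n\ln(n/\epsilon)$, so that the Euclidean ball is far from being the worst case. The upper bounds combine exponential tilting with the varentropy inequality, following an idea of Brazitikos, Giannopoulos and Pafis. The main step is that, with respect to any log-concave probability measure, a polyhedral convex function is a logarithmic Laplace transform up to an error of variance at most $4n$.
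\end{abstract}

\section{Introduction}\label{section-1}

We ask how many half-spaces are needed to describe a high-dimensional convex set, when the error is measured by the size of the symmetric difference. Let $\PN$ be the family of all intersections of at most $N$ closed half-spaces of $\R^n$, and let $\gamma_n$ be the standard Gaussian measure. We define $N_{\gamma}(n,\epsilon)$ as the least $N$ such that for every convex set $K\subseteq\R^n$ there is $P\in\PN$ with
\begin{equation}\label{eq:def-gamma}\gamma_n(K\sd P)\ls\epsilon .\end{equation}
Likewise, $N_{\rm vol}(n,\epsilon)$ is the least $N$ such that for every convex body $K\subset\R^n$ there is $P\in\PN$ with
\begin{equation}\label{eq:def-vol}|K\sd P|\ls\epsilon |K|.\end{equation}
No inclusion between $K$ and $P$ is required. Our goal is to find the order of the logarithms of these two numbers.

The Gaussian problem was introduced by De, Nadimpalli and Servedio \cite{DNS}. They proved that $N_{\gamma}(n,\epsilon)\ls (n/\epsilon)^{Cn}$, and that at constant accuracy the Euclidean ball of measure $1/2$ requires $\exp(\Theta(\sqrt n))$ half-spaces. They also approximated the $\ell_p$-balls, $1\ls p<2$, with subexponentially many half-spaces. This leaves open whether the number needed for an arbitrary convex set is subexponential, exponential or superexponential in the dimension. Our first result answers this question and improves both general bounds.

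\begin{theorem}\label{th:intro-1}There are absolute constants $c,C,\epsilon_0>0$ such that, for all $n\gr 2$ and $0<\epsilon\ls\epsilon_0$,
$$\Big(\frac1\epsilon\Big)^{cn}\ls N_{\gamma}(n,\epsilon)\ls \frac{1}{\epsilon^{3}}\Big(\frac{C\sqrt{\ln(1/\epsilon)}}{\epsilon}\Big)^{n/2}.$$
In particular, $\ln N_{\gamma}(n,\epsilon)\approx n\ln(1/\epsilon)$.
\end{theorem}

For the volume, the best general estimate known to us is $N_{\rm vol}(n,\epsilon)\ls (Cn/\epsilon)^{(n-1)/2}$, while $(C/\epsilon)^{(n-1)/2}$ facets suffice for the ball; references are given in Section~\ref{section-2}. We replace $n$ by $\sqrt n$ in the base, and we show that some power of $n$ must remain.

\begin{theorem}\label{th:intro-2}There are absolute constants $c,C,\epsilon_0>0$ such that, for all $n\gr 2$ and $0<\epsilon\ls\epsilon_0$,
$$\Big(\frac n\epsilon\Big)^{cn}\ls N_{\rm vol}(n,\epsilon)\ls \Big(\frac{C\sqrt n}{\epsilon}\Big)^{n/2+2}.$$
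In particular, $\ln N_{\rm vol}(n,\epsilon)\approx n\ln(n/\epsilon)$.
\end{theorem}

Thus, at a fixed accuracy, some convex bodies need $n^{cn}$ facets although the ball needs only $C^n$. This contrasts with Macbeath's theorem \cite{Macbeath}, by which the ball is the worst case for inscribed polytopes with a given number of vertices.

The upper bounds grow out of an idea that Brazitikos, Giannopoulos and Pafis \cite{BGP} used to study thresholds for the measure of random convex hulls. They passed from the uniform measure on a convex body to its exponential tilts. The tilts are log-concave, so by the theorem of Nguyen \cite{Nguyen} and Wang \cite{Wang} their log-densities have variance at most $n$, however strong the tilt is. As a result, the logarithm of the reciprocal of the half-space depth and the Cram\'er transform differ by only $O(\sqrt n)$. We apply the same principle to a family of tilts whose mixture is a prescribed measure. For a positive measure $\nu$ with finite support write
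$$\Lambda_{\nu}(x)=\ln\int e^{\langle \xi,x\rangle}d\nu(\xi),$$
and call a function \emph{polyhedral} if it is a maximum of finitely many affine functions.

\begin{theorem}\label{th:intro-3}Let $\mu$ be a log-concave probability measure on $\R^n$ with density $e^{-V}$, and let $g$ be polyhedral. There is a positive measure $\nu$, supported on the finitely many values of $\nabla g$, such that
$$\Var_{\mu}(V+\Lambda_{\nu}-g)\ls n\qquad\hbox{and}\qquad \|\Lambda_{\nu}-g\|_{L^2(\mu)}\ls 2\sqrt n .$$
\end{theorem}

The bounds depend neither on the size of $g$ nor on the number of its pieces. For affine $g$ the first one is the Nguyen--Wang inequality. Theorem~\ref{th:intro-3} is proved in Section~\ref{section-3}. In Section~\ref{section-4} we sample from the support of $\nu$ and obtain the next estimate, which gives both upper bounds.

\begin{theorem}\label{th:intro-4}Let $\mu$ and $g$ be as in Theorem~$\ref{th:intro-3}$, and let $f=e^{-V}$. Suppose that $V$ and $g$ are $n$-Lipschitz on $\R^n$ for the norm of a symmetric convex body $T$. Then, for all $N\gr1$ and $\tau>0$, there is a maximum $g_N$ of $N$ affine functions such that
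$$\int\min\{|g_N-g|,\tau\}\,d\mu\ls 5\sqrt n+\tau\, C^n\big(N^2\,|T|\,\|f\|_{\infty}\big)^{-1/4}.$$
\end{theorem}

The lower bounds are proved in Section~\ref{section-5}, where we perturb the Euclidean ball by a random wave. The Hessian of a polyhedral function is a positive measure carried by finitely many convex sets. We show that, unless there are very many of these sets, they are too large to follow the oscillations of the wave.

\section{Notation, tools and earlier work}\label{section-2}

We work in $\R^n$, $n\gr2$, with Euclidean unit ball $B_2^n$ and uniform probability measure $\sigma$ on $S^{n-1}$. Both the Euclidean norm and the volume are written $|\cdot|$, and $G$ is a standard Gaussian vector, independent of everything else. By $c,C,c_1,\ldots$ we mean positive absolute constants, not necessarily the same at each occurrence, and $a\approx b$ stands for $ca\ls b\ls Ca$. If $K$ is closed and convex with $0\in{\rm int}(K)$, then $\|\cdot\|_K$ is its gauge, $\rho_K(\theta)=1/\|\theta\|_K\in(0,\infty]$ is its radial function and $K^{\circ}$ is its polar.

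\subsection{Convex bodies, log-concave measures and Gaussian processes}

We refer to \cite{AGM} for the following classical facts. A convex body $K$ with $0\in{\rm int}(K)$ satisfies $\int e^{-\|x\|_K}dx=n!|K|$ and the Rogers--Shephard inequality $|K-K|\ls4^n|K|$. For a symmetric convex body $T$, the Bourgain--Milman and Santal\'o inequalities give
\begin{equation}\label{eq:santalo}c^n\ls |T|\,|nT^{\circ}|\ls C^n.\end{equation}
By Pr\'ekopa's theorem, marginals and convolutions of log-concave functions are log-concave.

If $\mu$ is a log-concave probability measure with density $f=e^{-V}$ and barycenter $z$, then
\begin{equation}\label{eq:nguyen}\Var_{\mu}(V)\ls n\qquad\hbox{and}\qquad \|f\|_{\infty}\ls e^nf(z).\end{equation}
The first inequality is the one of \cite{Nguyen,Wang} and the second is due to Fradelizi \cite{Fradelizi}. By the Brascamp--Lieb inequality \cite{BL}, the measure $\gamma_n$ conditioned on a convex body has covariance matrix at most $I_n$.

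Let $h$ denote differential entropy, and let $J(Y)=\E|\nabla\ln f_Y(Y)|^2$ be the Fisher information of a random vector with density $f_Y$. We need a standard property of the heat flow.

\begin{lemma}\label{lem:fisher}Let $X$ be a log-concave random vector in $\R^n$, possibly supported on a hyperplane. For $0<s<1$,
$$s^2\ln(1/s)\,J(X+sG)\ls h(X+G)-h(X+sG).$$
\end{lemma}

\begin{proof}Let $Y_t=X+\sqrt tG$ and $H_t=-\nabla^2\ln f_{Y_t}(Y_t)$. Then $H_t\succeq0$ by log-concavity, and $H_t=t^{-1}I_n-t^{-2}\Cov(X|Y_t)\preceq t^{-1}I_n$. We have $J(Y_t)=\E\,{\rm tr}H_t$, $\frac{d}{dt}h(Y_t)=\frac12J(Y_t)$ and $\frac{d}{dt}J(Y_t)=-\E\,{\rm tr}H_t^2$; see \cite{Villani}. Hence $\frac{d}{dt}J(Y_t)\gr -J(Y_t)/t$, so $tJ(Y_t)$ is non-decreasing. Integrate $\frac12J(Y_t)$ over $[s^2,1]$.\end{proof}

For $2\ls p\ls n$, let $\mu_p$ be the probability measure with density proportional to $e^{-W}$, where $W(x)=\frac np(|x|^2/n)^{p/2}$. Note that $\mu_2=\gamma_n$. Under $\mu_p$, the variable $W$ has the Gamma distribution with parameter $k=n/p\gr1$. Therefore $\sqrt{np}\,\ln(|x|/\sqrt n)=\sqrt k\ln(W/k)$ has density
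$$\frac{k^ke^{-k}}{\sqrt k\,\Gamma(k)}\exp\Big(-k\big(e^{s/\sqrt k}-1-s/\sqrt k\big)\Big).$$
By Stirling's formula,
\begin{equation}\label{eq:radial}\hbox{the density of $\sqrt{np}\,\ln(|x|/\sqrt n)$ under $\mu_p$ is at most $C$ on $\R$ and at least $c$ on $[-3,3]$.}\end{equation}

Finally, let $(Z_a)$ be a continuous centered Gaussian process indexed by a subset of $CB_2^{2n}$, with $\|Z_a\|_2\ls C$ and $\|Z_a-Z_b\|_2\ls C|a-b|$. Dudley's entropy bound and Gaussian concentration (see \cite{Vershynin}) give
\begin{equation}\label{eq:dudley}\Prob\Big(\sup_a|Z_a|>C_1\sqrt n+u\Big)\ls 2e^{-cu^2},\qquad u>0.\end{equation}

\subsection{Earlier results}

Dudley \cite{Dudley} and Bronshtein and Ivanov \cite{BI} found the order $N^{-2/(n-1)}$ for approximation in the Hausdorff distance in a fixed dimension. Nasz\'odi, Nazarov and Ryabogin \cite{NNR} proved that every convex body $K$ with barycenter at the origin satisfies $(1-\delta)K\subseteq P\subseteq K$ for a polytope $P$ with at most $C^n\delta^{-(n-1)/2}$ vertices. Polarity and the choice $\delta=c\epsilon/n$ give the estimate $N_{\rm vol}(n,\epsilon)\ls(Cn/\epsilon)^{(n-1)/2}$ quoted above. If $\epsilon\gr e^{-n}$, the exponent $n/2+2$ in Theorem~\ref{th:intro-2} can be replaced by $(n-1)/2$ after a change of $C$.

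Ludwig, Sch\"utt and Werner \cite{LSW} discovered that, for the ball, dropping the inclusion improves the error by a factor of order $n$. Kur \cite{Kur} showed that the least relative error for the ball with $N\gr10^n$ facets is $N^{-2/(n-1)}$, up to absolute constants. See \cite{GHK} for recent work on the ball.

In the Gaussian setting, the approximation of the ball in \cite{DNS} is a variant of the random polytope of Nazarov \cite{Nazarov}. Ball's bound on Gaussian surface area \cite{Ball} was used in \cite{KOS} to show that, at constant accuracy, indicators of convex sets are approximated in $L^2(\gamma_n)$ by polynomials of degree $O(\sqrt n)$. For this reason, counting convex sets cannot give an exponential lower bound for $N_{\gamma}$. The lower bound for the ball in \cite{DNS} uses the derivative of Gaussian measure under dilation. The same type of quantity appears in Section~\ref{section-5} as the total mass of a Laplacian.

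\section{Convex functions as logarithmic Laplace transforms}\label{section-3}

We start with a version of the varentropy inequality that involves a parameter. The proof extends the argument of Fradelizi, Madiman and Wang \cite{FMW} for \eqref{eq:nguyen}.

\begin{lemma}\label{lem:two-parameter}Let $e^{-V}$ be a log-concave probability density on $\R^n$. Let $Q:\R^n\times\R\to[0,\infty)$ be smooth and convex, with bounded first and second derivatives. Set $U(x,s)=V(x)+Q(x,s)$ and $p(s)=\int e^{-U(x,s)}dx$. Then, at $s=0$ and with respect to the probability density $e^{-U(\cdot,0)}/p(0)$,
$$\Cov(U,\partial_sU)^2\ls\big(n-\Var(U)\big)\cdot\big(-(\ln p)''(0)\big),$$
and both factors on the right are non-negative.
\end{lemma}

\begin{proof}The function $(y,\theta,s)\mapsto\theta U(y/\theta,s/\theta)$ is convex on $\{\theta>0\}$. By Pr\'ekopa's theorem,
$$F(\theta,s)=\ln\int e^{-\theta U(y/\theta,s/\theta)}dy=n\ln\theta+\ln\int e^{-\theta U(x,s/\theta)}dx$$
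is concave. Observe that $-\partial_sF(\theta,0)$ is the mean of $\partial_sU(\cdot,0)$ for the density proportional to $e^{-\theta U(\cdot,0)}$. Hence, at the point $(1,0)$,
$$\partial_{\theta}^2F=\Var(U)-n,\qquad \partial_{\theta}\partial_sF=\Cov(U,\partial_sU),\qquad \partial_s^2F=(\ln p)''(0).$$
The lemma states that this Hessian is negative semi-definite.\end{proof}

Let $\mu$ and $g$ be as in Theorem~\ref{th:intro-3}. Let $\ell_1,\ldots,\ell_m$ be the distinct affine pieces of $g$ for which $p_i:=\mu(\{g=\ell_i\})>0$. Then $\sum_ip_i=1$ and $g=\max_i\ell_i$ on the support of $\mu$. For $t\gr1$ and $a\in\R^m$ define
\begin{equation}\label{eq:Phi}\Phi_{t,a}(x)=\ln\sum_{i=1}^mp_ie^{t(\ell_i(x)-a_i)},\qquad w_i(x)=p_ie^{t(\ell_i(x)-a_i)-\Phi_{t,a}(x)}.\end{equation}
The $w_i$ are positive and sum to $1$. Consequently the matrix $\Sigma$ given by
\begin{equation}\label{eq:Sigma}(\Sigma b)_i=\int w_i\Big(b_i-\sum_jw_jb_j\Big)d\mu,\qquad b\in\R^m,\end{equation}
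is symmetric and positive semi-definite, and its kernel consists of the constant vectors.

The next lemma is the semi-discrete case of well-known facts on Schr\"odinger potentials; see \cite{Leonard,NW}. Differentiation of these potentials in $t$, together with the Pr\'ekopa--Leindler inequality, was used by Delalande \cite{Delalande} to obtain rates of convergence that depend on the discrete measure.

\begin{lemma}\label{lem:balance}There is a smooth curve $a(t)$, $t\gr1$, along which $\int w_i\,d\mu=p_i$ for all $i$, and such that $\Phi_t:=\Phi_{t,a(t)}$ satisfies $\Phi_t/t\to g$ uniformly on the support of $\mu$ as $t\to\infty$.
\end{lemma}

\begin{proof}On $H=\{a:\sum p_ia_i=0\}$ consider $\Theta_t(a)=t^{-1}\int\Phi_{t,a}\,d\mu$ and $\Theta(a)=\int\max_i(\ell_i-a_i)\,d\mu$. We have $|\Theta_t-\Theta|\ls t^{-1}\max_i\ln(1/p_i)$. Also, $\Theta(a)\gr\max_i(\int\ell_i\,d\mu-a_i)$, which tends to infinity as $|a|\to\infty$ in $H$. The Hessian $t\Sigma$ of $\Theta_t$ is positive definite on $H$. So $\Theta_t$ has a unique minimizer $a(t)$, which is bounded and smooth in $t$. Since $\partial_i\Theta_t=-\int w_i\,d\mu$, the numbers $\int w_i\,d\mu$ are proportional to the $p_i$ at the minimizer, hence equal to them.

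A limit point $a$ of $a(t)$, as $t\to\infty$, minimizes $\Theta$. Let $g_a=\max_i(\ell_i-a_i)$. On $\{g=\ell_i\}$ we have $g_a-g\gr-a_i$, and integration gives $\Theta(a)\gr\Theta(0)$. Equality must hold, so $g_a-g=-a_i$ $\mu$-almost everywhere on $\{g=\ell_i\}$. The continuous function $g_a-g$ thus takes finitely many values on the convex support of $\mu$, and is constant there. It follows that all $a_i$ are equal, that is, $a=0$. Hence $a(t)\to0$, which proves the last assertion.\end{proof}

\begin{proposition}\label{prop:derivative}For every $t\gr1$, the function $k_t=V+\Phi_t-t\,\partial_t\Phi_t$ satisfies $\Var_{\mu}(k_t)\ls n$.
\end{proposition}

\begin{proof}Fix $t$, and let $(I,X)$ have the joint law $w_i(x)\,d\mu(x)$. Then $X$ has law $\mu$ and $\Prob(I=i)=p_i$. Given $I=i$, the density of $X$ is proportional to $e^{-U_i}$, where $U_i=V-\ln w_i$ is convex. We write $U=U_I(X)$ and $k=k_t(X)$.

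Let $r=t\,\partial_t\ln w_I(X)$, the derivative being taken along $a(t)$. Differentiating $\sum_iw_i=1$ and $\int w_i\,d\mu=p_i$ we get
$$\E(r|X)=\E(r|I)=0.$$
On the other hand, \eqref{eq:Phi} gives $r=k-U-\ln p_I-t^2a_I'(t)$. Therefore
\begin{equation}\label{eq:decomposition}U-\E(U|I)=k-\E(k|I)-r.\end{equation}
As $r$ is orthogonal to functions of $X$ and to functions of $I$, we obtain
\begin{equation}\label{eq:inside}\E\,\Var(k|I)\ls v:=\E\,\Var(U|I).\end{equation}
Set $m_i=\E(k|I=i)-\E k$. Since $\Var(k)=\E\,\Var(k|I)+\E m_I^2$, it remains to prove that $\E m_I^2\ls n-v$.

We have $\sum_ip_im_i=0$, so there is $b\in\R^m$ with $(\Sigma b)_i=p_im_i$ for all $i$. Define
$$w_i(x,s)=\frac{w_i(x)e^{sb_i}}{\sum_jw_j(x)e^{sb_j}},\qquad p_i(s)=\int w_i(x,s)\,d\mu(x),\qquad Z=b_I-\sum_jw_j(X)b_j.$$
Then $Z=\partial_s\ln w_I(X,s)|_{s=0}$, and
$$\E(Z|X)=0,\qquad \E(Z|I)=m_I,\qquad \E(Zr)=0,\qquad p_i'(0)=p_im_i.$$
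Multiplying \eqref{eq:decomposition} by $Z$ and taking expectations, we find
\begin{equation}\label{eq:cov}\E\,\Cov(U,Z|I)=-\E m_I^2.\end{equation}
Moreover, $\sum_ip_i(s)=1$ for all $s$, and hence
\begin{equation}\label{eq:curvature}-\sum_ip_i\,(\ln p_i)''(0)=\sum_i\frac{p_i'(0)^2}{p_i}=\E m_I^2.\end{equation}
The function $Q(x,s)=-\ln w_i(x,s)$ is the logarithm of a sum of exponentials of affine functions of $(x,s)$. So Lemma~\ref{lem:two-parameter} applies for each $i$. Together with the Cauchy--Schwarz inequality, \eqref{eq:cov} and \eqref{eq:curvature}, it gives $v\ls n$ and
$$(\E m_I^2)^2\ls(n-v)\,\E m_I^2.$$
This is the required bound.\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:intro-3}$]For $u>1$,
$$\int_1^uk_t\,\frac{dt}{t^2}=\Big(1-\frac1u\Big)V+\Phi_1-\frac{\Phi_u}{u}.$$
By Minkowski's inequality and Proposition~\ref{prop:derivative}, the left-hand side has standard deviation at most $\sqrt n$. Letting $u\to\infty$ we get $\Var_{\mu}(V+\Phi_1-g)\ls n$. By \eqref{eq:nguyen}, $\Var_{\mu}(\Phi_1-g)\ls4n$. Finally, $\Phi_1+\int(g-\Phi_1)\,d\mu$ equals $\Lambda_{\nu}$ for a positive measure $\nu$ supported on the slopes of the $\ell_i$.\end{proof}

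We record the structure that the proof provides. There are affine functions $\lambda_i$, with slopes $\xi_i=\nabla\ell_i$, such that
\begin{equation}\label{eq:tilts}\Lambda_{\nu}=\ln\sum_ip_ie^{\lambda_i},\qquad\hbox{and each}\quad f_i:=e^{\lambda_i-\Lambda_{\nu}}f\quad\hbox{is a probability density.}\end{equation}
Thus $f=\sum_ip_if_i$ is a mixture of exponential tilts of the log-concave function $e^{-\Lambda_{\nu}}f$.

\section{Random polyhedra and the upper bounds}\label{section-4}

The number of samples that we need is controlled by the heights of the tilts $f_i$. We estimate them by means of the volume product, a tool that is familiar in polytopal approximation (see e.g.\ \cite{AAFM,NNR}).

\begin{lemma}\label{lem:envelope}Under the assumptions of Theorem~$\ref{th:intro-4}$, the function $S=\max_if_i$ satisfies $\int S^2\,dx\ls C^n/|T|$.
\end{lemma}

\begin{proof}For $\xi\in\R^n$ let $f^{\xi}$ be the probability density proportional to $e^{\langle\xi,x\rangle-\Lambda_{\nu}(x)}f(x)$. We put $f^{\xi}=0$ if this function is not integrable. Note that $f_i=f^{\xi_i}$ and $\xi_i\in nT^{\circ}$. In particular, $\Lambda_{\nu}$ is $n$-Lipschitz for $\|\cdot\|_T$.

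Fix $i$. Let $M=f_i(x_0)$ be the maximum of $f_i$, and let $L=\{y:f_i(x_0+y)\gr e^{-3n}M\}$. This is a convex body with $|L|\ls e^{3n}/M$. It contains $T$, because $\ln f_i$ is $3n$-Lipschitz. So the symmetric body $D=n(L-L)^{\circ}$ is contained in $nT^{\circ}$. By \eqref{eq:santalo} and the Rogers--Shephard inequality, $|D|\gr c^nM$.

Log-concavity gives $f_i(x_0+y)\ls Me^{3n-3n\|y\|_L}$ for all $y$. If $\eta\in D$, then $\langle\eta,y\rangle\ls n\|y\|_L$, and
$$\int e^{\langle\eta,y\rangle}f_i(x_0+y)\,dy\ls Me^{3n}\frac{n!\,|L|}{(2n)^n}\ls e^{6n}.$$
Therefore $f^{\xi_i+\eta}(x)\gr e^{-6n}e^{\langle\eta,x-x_0\rangle}f_i(x)$. Integrating over $\eta\in D$ and using the symmetry of $D$, we get
$$\int_{2nT^{\circ}}f^{\xi}(x)\,d\xi\gr e^{-6n}|D|\,f_i(x)\gr c_1^nf_i(x)^2.$$
The left-hand side does not depend on $i$. We take the maximum over $i$ and integrate in $x$. This gives $c_1^n\int S^2\ls|2nT^{\circ}|\ls C^n/|T|$.\end{proof}

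To pass from a sum of exponentials to a maximum we use the classical Gumbel trick; compare the Poisson representation of Li and El Gamal \cite{LiElGamal}.

\begin{proof}[Proof of Theorem~$\ref{th:intro-4}$]Let $I_1,\ldots,I_N$ have the law $(p_i)$ and let $E_1,\ldots,E_N$ be standard exponential variables, all independent. Define
$$g_N(x)=\max_{k\ls N}\big(\lambda_{I_k}(x)-\ln(NE_k)\big),\qquad Z(x)=\frac1N\sum_{k=1}^N\frac{f_{I_k}(x)}{f(x)}.$$
Fix $x$. A minimum of independent exponential variables is exponential, with the sum of the rates. Hence, by \eqref{eq:tilts},
$$g_N(x)=\Lambda_{\nu}(x)+\ln Z(x)-\ln E(x),$$
where $E(x)$ is standard exponential. We have $\E Z(x)=1$ and $\Var(Z(x))\ls S(x)/(Nf(x))$. So $|\ln Z(x)|\ls\ln2$ outside an event of probability at most $4S(x)/(Nf(x))$. Since $\ln2+\E|\ln E(x)|\ls3$, Theorem~\ref{th:intro-3} gives
$$\E\int\min\{|g_N-g|,\tau\}\,d\mu\ls2\sqrt n+3+\tau\int\min\{f,4S/N\}\,dx.$$
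If $f$ is maximal at $x_0$, then $f(\frac13x_0+\frac23x)\gr\|f\|_{\infty}^{1/3}f(x)^{2/3}$, and so $\int f^{2/3}\ls(3/2)^n\|f\|_{\infty}^{-1/3}$. By H\"older's inequality and Lemma~\ref{lem:envelope},
$$\int\min\{f,4S/N\}\ls\frac2{\sqrt N}\int\sqrt{fS}\ls\frac2{\sqrt N}\Big(\int S^2\Big)^{1/4}\Big(\int f^{2/3}\Big)^{3/4}\ls C^n\big(N^2|T|\,\|f\|_{\infty}\big)^{-1/4}.$$
Some realization of $g_N$ satisfies the required bound.\end{proof}

Next, we pass from functions to their level sets.

\begin{lemma}\label{lem:sets}Let $K$ be a polytope and let $L\subseteq K$ be a symmetric convex body. Let $f=e^{-V}$ be a log-concave probability density, where $V$ is $n$-Lipschitz for $\|\cdot\|_L$. Suppose that $\varphi\gr0$ satisfies
\begin{equation}\label{eq:domination}t^{-n}\varphi(x/t)\ls Af(x)\qquad\hbox{for all }x\in\R^n\hbox{ and }1\ls t\ls1+\delta.\end{equation}
Then, for every $0<\eta\ls1$ and $N\gr1$, there is $P\in\PN$ such that
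$$\int_{K\sd P}\varphi\,dx\ls A\Big(\frac{5\eta}{\delta\sqrt n}+C^n\big(N^2\eta^n|L|\,\|f\|_{\infty}\big)^{-1/4}\Big).$$
\end{lemma}

\begin{proof}Let $\beta=n/\eta$. Apply Theorem~\ref{th:intro-4} with $g=\beta\|\cdot\|_K$, $T=\eta L$ and $\tau=\beta\delta$, and set $P_t=t^{-1}\{g_N\ls\beta t\}\in\PN$. If $x/t\in K\sd P_t$, then $\beta t$ lies between $g(x)$ and $g_N(x)$. By a change of variables and \eqref{eq:domination},
$$\frac1\delta\int_1^{1+\delta}\int_{K\sd P_t}\varphi\,dx\,dt\ls\frac A{\beta\delta}\int\min\{|g_N-g|,\beta\delta\}\,f\,dx.$$
Choose $t$ for which the inner integral on the left is at most its average.\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~$\ref{th:intro-2}$]By approximation, it is enough to obtain the error $\epsilon/2$ when $K$ is a polytope. The average of $|K\cap(2z-K)|$ over $z\in K$ is $2^{-n}|K|$. So we may choose the origin in such a way that $L=K\cap(-K)$ has volume at least $2^{-n}|K|$. Take
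$$\varphi=\frac{{\bf 1}_K}{|K|},\qquad f(x)=\frac{n^n}{n!\,|K|}e^{-n\|x\|_K},\qquad\delta=\frac1{\sqrt n}.$$
For $1\ls t\ls1+\delta$ we have $t^{-n}e^{nt}n!/n^n\ls e\sqrt n\,e^{n(t-1-\ln t)}\ls5\sqrt n$. Thus \eqref{eq:domination} holds with $A=5\sqrt n$. Also, $|L|\,\|f\|_{\infty}\gr2^{-n}$. Lemma~\ref{lem:sets} gives
$$\frac{|K\sd P|}{|K|}\ls5\sqrt n\,\big(5\eta+C^n(N^2\eta^n)^{-1/4}\big).$$
This is at most $\epsilon/2$ if $\eta=\epsilon/(60\sqrt n)$ and $N\gr C^{2n}\eta^{-n/2-2}$.\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~$\ref{th:intro-1}$]If $\gamma_n(K)\ls\epsilon$ we take $P=\emptyset$. Otherwise we approximate $K$ from inside. It is then enough to obtain the error $\epsilon/2$ for a polytope $K$ with $\gamma_n(K)\gr\epsilon/2$.

Let $X,Y$ be independent, with the law of $\gamma_n$ conditioned on $K$, and let $z=\E X$. Jensen's inequality gives $e^{|z|^2}\ls\E e^{\langle z,X\rangle}\ls e^{|z|^2/2}/\gamma_n(K)$, so $|z|^2\ls2\ln(2/\epsilon)$. Put
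$$M=(K-z)\cap(z-K),\qquad L=M\cap\sqrt nB_2^n.$$
Since $\E|X+Y-2z|^2\ls2n$, the log-concave density $F$ of $X+Y$ gives mass at least $1/2$ to a ball of radius $2\sqrt n$. Hence $\|F\|_{\infty}\gr c^n$, and $F(2z)\gr c_1^n$ by \eqref{eq:nguyen}. For $y\in M$ we have $\|y\|_L\ls\max\{1,|y|/\sqrt n\}$, and so $|y|^2\gr n\|y\|_L-n$. Therefore
$$c_1^n\ls F(2z)\ls\frac4{\epsilon^2}\int_Me^{-|y|^2}dy\ls\frac{4e^n}{\epsilon^2}|L|.$$

We apply Lemma~\ref{lem:sets} to $K-z$ and $L$, with
$$\varphi(x)=(2\pi)^{-n/2}e^{-|x+z|^2/2},\qquad f(x)=\frac{n^{n/2}}{n!\,|B_2^n|}e^{-\sqrt n|x+z|},\qquad\delta=\frac1{\sqrt n\,(1+|z|)}.$$
By Stirling's formula, $\|f\|_{\infty}\approx(e/2\pi)^{n/2}$. For $1\ls t\ls1+\delta$,
$$\frac{|x+tz|^2}{2t^2}\gr\sqrt n\,|x+tz|-\frac{nt^2}2\gr\sqrt n\,|x+z|-1-\frac{nt^2}2.$$
It follows that $t^{-n}\varphi(x/t)\ls Ce^{n((t^2-1)/2-\ln t)}f(x)\ls Ce^{n(t-1)^2}f(x)$. So \eqref{eq:domination} holds with an absolute constant $A$. After translating back we obtain $P\in\PN$ with
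$$\gamma_n(K\sd P)\ls C\eta\,(1+|z|)+C^n(N^2\eta^n\epsilon^2)^{-1/4}.$$
It remains to take $\eta=c\epsilon/\sqrt{\ln(1/\epsilon)}$ and $N\gr C_1^n\eta^{-n/2}\epsilon^{-3}$.\end{proof}

\section{Lower bounds: perturbations of the Euclidean ball}\label{section-5}

For closed convex sets $K,P$ with the origin in their interior, and for $\delta>0$, define
$$d_{\delta}(K,P)=\int_{S^{n-1}}\min\Big\{1,\frac1\delta\Big|\ln\frac{\rho_P}{\rho_K}\Big|\Big\}\,d\sigma.$$
Unless $\epsilon$ is very small, both lower bounds will follow from the next statement.

\begin{proposition}\label{prop:hard}There are absolute constants $\alpha\in(0,\frac1{100})$, $c>0$ and $R_0\gr2$ with the following property. Let $R_0\ls R\ls n^{1/4}$ and $\delta=1/(R^2\sqrt n)$. There is a convex body $K\subseteq e^{\delta}\sqrt nB_2^n$, with $0\in{\rm int}(K)$ and $\sigma(\{\rho_K<e^{-\delta}\sqrt n\})\ls\alpha$, such that
$$P\in\PN,\quad 0\in{\rm int}(P),\quad d_{\delta}(K,P)\ls2\alpha\qquad\Longrightarrow\qquad\ln N\gr cn\ln R.$$
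\end{proposition}

Let $\Psi$ be the monochromatic random wave on $\R^n$, that is, the centered Gaussian field with
$$\E\,\Psi(x)\Psi(y)=\int_{S^{n-1}}\cos\langle\theta,x-y\rangle\,d\sigma(\theta).$$
It is stationary. Almost surely it is smooth, its derivatives have at most polynomial growth, and $\Delta\Psi=-\Psi$. If a real linear functional takes the value $m(\theta)$ on $e^{i\langle\theta,\cdot\rangle}$, then its value on $\Psi$ has variance $\int|m|^2d\sigma$. We shall use this together with the bound
\begin{equation}\label{eq:sphere-moments}\int(\sqrt n\langle\theta,u\rangle)^{2j}d\sigma(\theta)\ls(2j-1)!!\,|u|^{2j}.\end{equation}
Define
$$M_2(x)=\sup_{v\ne0}\frac{|\Psi(x+v)-\Psi(x)-\langle\nabla\Psi(x),v\rangle|}{|v|^2},\qquad M_3(x)=\sup_{u,w\in S^{n-1}}|\partial_u\partial_w^2\Psi(x)|.$$

\begin{lemma}\label{lem:wave}There is an absolute constant $A$ such that, for every $x$,
$$\Prob\big(M_2(x)>A/\sqrt n\big)\ls e^{-n}\qquad\hbox{and}\qquad\E\big(M_3(x)^2-A^2/n^2\big)_+\ls e^{-n}.$$
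\end{lemma}

\begin{proof}We may take $x=0$. By \eqref{eq:sphere-moments} and H\"older's inequality, the process $n^{3/2}\partial_u\partial_w^2\Psi(0)$, indexed by $(u,w)$, satisfies the assumptions of \eqref{eq:dudley}. This proves the second estimate.

For the first, write $v=r\sqrt n\,u$ with $r>0$ and $u\in S^{n-1}$. The functional $n|v|^{-2}(\Psi(v)-\Psi(0)-\langle\nabla\Psi(0),v\rangle)$ corresponds to $m(\theta)=\omega(r,\sqrt n\langle\theta,u\rangle)$, where
$$\omega(r,s)=\frac{e^{irs}-1-irs}{r^2}=-s^2\int_0^1(1-t)e^{irts}dt.$$
These two formulas give $|\omega|\ls s^2/2$, $|\partial_s\omega|\ls|s|$ and $|\partial_r\omega|\ls\min\{|s|^3,6|s|/r^2\}$. Hence \eqref{eq:dudley} applies to this process when it is indexed by $(u,\arctan r)$.\end{proof}

From now on $2\ls R\ls n^{1/4}$. We set
$$p=R^4,\qquad\delta=\frac1{R^2\sqrt n}=\frac1{\sqrt{np}},\qquad q(x)=\Psi(Rx),$$
and we let $f\propto e^{-W}$ be the density of $\mu=\mu_p$. With $\zeta(x)=(|x|^2/n)^{p/2-1}$ and $\hat x=x/|x|$ we have
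$$\nabla W=\zeta x,\qquad\nabla^2W=\zeta\big(I_n+(p-2)\,\hat x\otimes\hat x\big).$$
Both $\zeta$ and $|x|^2/n$ are at most $\max\{1,pW/n\}$. So their moments of any fixed order under $\mu$ are bounded by absolute constants. Our test function is
\begin{equation}\label{eq:phi}\phi=\frac1{R^4f}\sum_{i,j}\partial_i\partial_j\big(f\,\partial_i\partial_jq\big).\end{equation}
Clearly $\int\phi\,d\mu=0$. Since $\Delta q=-R^2q$, expanding the derivatives gives
$$R^4(\phi-q)=2R^2\zeta\langle\nabla q,x\rangle+\zeta^2\,\nabla^2q(x,x)+R^2\zeta q-(p-2)\,\zeta\,\nabla^2q(\hat x,\hat x).$$
By \eqref{eq:sphere-moments}, at a fixed $x$ these four terms have standard deviations at most $2R^3\zeta|x|/\sqrt n$, $2R^2\zeta^2|x|^2/n$, $R^2\zeta$ and $2R^2\zeta$. Therefore
\begin{equation}\label{eq:phi-q}\E\|\phi-q\|_{L^2(\mu)}^2\ls C/R^2\qquad\hbox{and}\qquad\E\|\phi\|_{L^2(\mu)}^2\ls C.\end{equation}
We test $\phi$ against the following smoothed indicator of the complement of a set $K$:
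$$u_K(x)=\frac1\delta\int_1^{1+\delta}{\bf 1}_{\{x\notin tK\}}\,dt.$$

We also need a weight. Let $\psi$ be the density of $G/R$, and put $\Pi=|\nabla f|*\psi+f*|\nabla\psi|$. Since $W\ls n$ on $\sqrt nB_2^n$, we have $\|f\|_{\infty}\ls C^n$. Moreover, $|\nabla W|\ls\sqrt n\max\{1,pW/n\}$ and $\int|\nabla\psi|\ls R\sqrt n$. It follows that
\begin{equation}\label{eq:Pi}\int\Pi\,dy\ls Cn\qquad\hbox{and}\qquad\|\Pi\|_{\infty}\ls C^n.\end{equation}

The main point is that a polyhedron with few facets is almost uncorrelated with $\phi$.

\begin{lemma}\label{lem:ridges}Fix a realization of $\Psi$ such that
\begin{equation}\label{eq:good-wave}\int\big(M_3(Ry)^2-A^2/n^2\big)_+\Pi(y)\,dy\ls1/n^2.\end{equation}
If $P\in\PN$ and $\gamma_n(4P)\gr2/3$, then
$$\Big|\int u_P\,\phi\,d\mu\Big|\ls C\sqrt{\frac{n+\ln N}{n\ln R}}.$$
\end{lemma}

\begin{proof}Every half-space containing $4P$ has Gaussian measure at least $2/3$, so $4P\supseteq\frac13B_2^n$. Thus $\|\cdot\|_P$ is $12$-Lipschitz, with Gaussian median at most $4$. By Gaussian concentration, $\E\|G\|_P\ls C$, that is, $\int\|\theta\|_P\,d\sigma\ls C/\sqrt n$.

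Let $F_t(x)=\max\{\|x\|_P,t\}+|x_1|$. Then $u_P=1+(F_1-F_{1+\delta})/\delta$. It is therefore enough to prove, for $F=F_1$ and for $F=F_{1+\delta}$, that
\begin{equation}\label{eq:ridge-goal}\Big|\int F\phi\,d\mu\Big|\ls C\delta\sqrt{\frac{n+\ln N}{n\ln R}}.\end{equation}

The function $F$ is $13$-Lipschitz and polyhedral, with $m\ls2(N+1)$ pieces. Its distributional Hessian is
$$\nabla^2F=\sum_e\lambda_e\,w_e\otimes w_e\;{\mathcal H}^{n-1}|_e.$$
Here $e$ runs over the at most $m^2$ convex sets of dimension $n-1$ along which two pieces meet, $w_e$ is a unit normal to $e$, and $\lambda_e>0$. Almost everywhere, $|x_1|\ls\langle\nabla F,x\rangle\ls\|x\|_P+|x_1|$. Integration by parts, polar coordinates and \eqref{eq:radial} then give
$$D:=\int f\,\Delta F=\int\zeta\langle\nabla F,x\rangle\,d\mu\approx1,\qquad\int|x|^2f\,\Delta F=\int(\zeta|x|^2-2)\langle\nabla F,x\rangle\,d\mu\ls Cn.$$
Let $(e,X)$ be a random pair with law $D^{-1}\lambda_ef\,{\mathcal H}^{n-1}|_e$, and let $Y=X+G/R$. In the rest of this proof, expectations refer to $e,X$ and $G$ only. Writing $H_e=\partial_{w_e}^2q$, we get from \eqref{eq:phi} that
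\begin{equation}\label{eq:ridge-identity}\int F\phi\,d\mu=DR^{-4}\,\E H_e(X).\end{equation}

One more integration by parts bounds the density of $Y$:
$$f_Y(y)=\frac1D\int\psi(y-x)f(x)\,\Delta F(dx)\ls C\int\big|\nabla_x\big(\psi(y-x)f(x)\big)\big|\,dx\ls C\,\Pi(y).$$
By \eqref{eq:good-wave}, this implies
\begin{equation}\label{eq:gradient-H}\E|\nabla H_e(Y)|^2\ls R^6\,\E M_3(RY)^2\ls CR^6/n^2.\end{equation}
By \eqref{eq:Pi}, it also implies $h(Y)\gr-Cn$, and hence $h(Y|e)\gr-Cn-2\ln m$. On the other hand, $\E|X|^2\ls Cn$ gives $h(X+G|e)\ls h(X+G)\ls Cn$. Given $e$, the vector $X$ is log-concave, because $e$ is convex. We apply Lemma~\ref{lem:fisher} conditionally on $e$, with $s=1/R$, and obtain
\begin{equation}\label{eq:fisher-bound}\E|\nabla\ln f_{Y|e}(Y)|^2\ls CR^2\,\frac{n+\ln N}{\ln R}.\end{equation}

Finally, $\Delta H_e=-R^2H_e$. This gives $H_e*\psi=\exp(-1/2)H_e$, and also
$$\E H_e(Y)=-R^{-2}\,\E\,\Delta H_e(Y)=R^{-2}\,\E\big\langle\nabla H_e(Y),\nabla\ln f_{Y|e}(Y)\big\rangle.$$
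By the Cauchy--Schwarz inequality, \eqref{eq:gradient-H} and \eqref{eq:fisher-bound},
$$|\E H_e(X)|\ls\frac{CR^2}{\sqrt n}\sqrt{\frac{n+\ln N}{n\ln R}}.$$
Inserting this into \eqref{eq:ridge-identity} we get \eqref{eq:ridge-goal}.\end{proof}

\begin{proof}[Proof of Proposition~$\ref{prop:hard}$]We choose a small absolute constant $\kappa\ls\min\{1/10,1/A\}$, and then a large $R_0$ depending on $\kappa$. The constants $C$ and $c_1$ below do not depend on $\kappa$. Since $n\gr R_0^4$, the dimension is large. Define
$$g(x)=\frac{|x|^2}n+\kappa\delta\,q(x),\qquad K_0=\{g\ls1\},\qquad K=\overline{\rm conv}(K_0)\cap e^{\delta}\sqrt nB_2^n.$$

\smallskip
\noindent\emph{Step 1: $K$ is close to $K_0$.} Suppose that $M_2(Rx)\ls A/\sqrt n$. Then, for every $v$,
$$g(x+v)-g(x)-\langle\nabla g(x),v\rangle\gr\Big(\frac1n-\frac{\kappa\delta R^2A}{\sqrt n}\Big)|v|^2=\frac{1-\kappa A}n|v|^2\gr0.$$
So the tangent affine function of $g$ at $x$ is at most $1$ on $\overline{\rm conv}(K_0)$. In particular, $x\notin K\setminus K_0$. If instead $x\in K_0\setminus K$, then $|x|^2/n>1+\delta$, which forces $q(x)<-1/\kappa$. By Lemma~\ref{lem:wave}, every fixed $x$ satisfies
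$$\Prob(x\in K\sd K_0)\ls e^{-n}+3\kappa^4\ls4\kappa^4.$$
Hence $\E\|u_K-u_{K_0}\|_{L^2(\mu)}^2\ls4\kappa^4$.

\smallskip
\noindent\emph{Step 2: $K$ is correlated with $\phi$.} Let $1\ls t\ls1+\delta$. We have $x\notin tK_0$ exactly when $q(x/t)>b$, where $b=(1-|x|^2/(t^2n))/(\kappa\delta)$. By Gaussian regression,
$$\E\big({\bf 1}_{\{x\notin tK_0\}}\,q(x)\big)=\E\big(q(x)q(x/t)\big)\,\frac{e^{-b^2/2}}{\sqrt{2\pi}}\gr\frac{e^{-b^2/2}}{\sqrt{2\pi}}-\frac{R^2\delta^2|x|^2}{2n}.$$
If $|\ln(|x|/(t\sqrt n))|\ls\kappa\delta$, then $|b|\ls3$. By \eqref{eq:radial}, the set of such $x$ has $\mu$-measure at least $c\kappa$. We integrate in $x$ and $t$, and use Step~1 and \eqref{eq:phi-q} to replace $K_0$ by $K$ and $q$ by $\phi$. The result is
\begin{equation}\label{eq:signal}\E\int u_K\phi\,d\mu\gr c_1\kappa-C\kappa^2-C/R.\end{equation}

\smallskip
\noindent\emph{Step 3: choice of a realization.} Let ${\mathcal B}=\{\theta\in S^{n-1}:e^{-\delta}\sqrt n\,\theta\notin K\}$. For $\theta\in{\mathcal B}$ we have $q(e^{-\delta}\sqrt n\,\theta)>1/\kappa$, and so $\E\,\sigma({\mathcal B})\ls C\kappa^{12}$. Set $\alpha=\kappa^8$. Let $\Omega$ be the event that
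$$\sigma({\mathcal B})\ls\alpha,\qquad\|\phi\|_{L^2(\mu)}\ls\kappa^{-2},\qquad\hbox{and \eqref{eq:good-wave} holds.}$$
Markov's inequality, \eqref{eq:phi-q}, \eqref{eq:Pi} and Lemma~\ref{lem:wave} give $\Prob(\Omega^c)\ls C\kappa^4+Cn^3e^{-n}\ls2C\kappa^4$. By the Cauchy--Schwarz inequality, $\Omega^c$ contributes at most $C\kappa^2$ to the expectation in \eqref{eq:signal}. If $\kappa$ is small and $R_0$ is large, we can therefore fix a realization in $\Omega$ such that
$$\int u_K\phi\,d\mu\gr c_1\kappa/2.$$
The convex set $K$ contains more than half of a sphere centered at the origin. So it is a convex body with $0\in{\rm int}(K)$.

\smallskip
\noindent\emph{Step 4: conclusion.} Let $P\in\PN$ satisfy $0\in{\rm int}(P)$ and $d_{\delta}(K,P)\ls2\alpha$. By \eqref{eq:radial}, the density of $\ln|x|$ under $\mu$ is at most $C/\delta$. Hence
$$\|u_K-u_P\|_{L^2(\mu)}^2\ls\sup_{t>0}\mu\big(t(K\sd P)\big)\ls Cd_{\delta}(K,P)\ls2C\kappa^8.$$
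For small $\kappa$ this gives $\int u_P\phi\,d\mu\gr c_1\kappa/2-C\kappa^2\gr c_1\kappa/4$. Furthermore, $\rho_P\gr e^{-2\delta}\sqrt n\gr\sqrt n/2$ outside a set of directions of measure $3\alpha$. Since $\Prob(|G|\ls2\sqrt n)\gr3/4$, we get $\gamma_n(4P)\gr\frac34(1-3\alpha)\gr\frac23$. Lemma~\ref{lem:ridges} now yields
$$n+\ln N\gr c\kappa^2n\ln R.$$
For large $R_0$, the term $n$ is absorbed by the right-hand side.\end{proof}

When $\epsilon$ is smaller than a negative power of $n$, the ball itself is a sufficient example. The following crude estimate is all that we need; sharper ones for the volume are found in \cite{LSW,Kur}.

\begin{lemma}\label{lem:ball}Let $P\in\PN$ with $0\in{\rm int}(P)$, and let $0<\tau\ls1$. If $\sigma(\{|\ln\rho_P|>\tau\})\ls1/100$, then
$$N+1\gr\tfrac12(Cn\tau)^{-(n-1)/2}.$$
\end{lemma}

\begin{proof}Divide $B_2^n$ into at most $N+1$ convex cells, on each of which $\|\cdot\|_P$ is linear. Choose a cell with probability proportional to its volume, and then choose $X,Y$ independently and uniformly in it. Both points are uniform in $B_2^n$. Let $Z=(1-\frac1n)X+\frac1nY$. Given the cell and $Y$, the point $Z$ is uniform on a subset of the cell of relative volume $(1-\frac1n)^n\gr\frac14$. So the density of $Z$ is at most $4$ times the uniform one.

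Consequently, with probability at least $1-\frac6{100}-\frac2{16}>\frac12$, we have $|X|,|Y|\gr\frac14$, and $|\,\|x\|_P-|x|\,|\ls2\tau$ for $x=X,Y,Z$. On this event, linearity of $\|\cdot\|_P$ on the cell gives $(1-\frac1n)|X|+\frac1n|Y|-|Z|\ls4\tau$. Therefore
$$\frac1n\Big(1-\frac1n\Big)|X|\,|Y|\,|\hat X-\hat Y|^2=\Big(\Big(1-\frac1n\Big)|X|+\frac1n|Y|\Big)^2-|Z|^2\ls8\tau,$$
and so $|\hat X-\hat Y|^2\ls256n\tau$. A spherical cap of radius $s$ has measure at most $(Cs)^{n-1}$. Each cell thus contributes at most $(Cn\tau)^{(n-1)/2}$ to the probability of the last inequality, and the lemma follows.\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems~$\ref{th:intro-1}$ and~$\ref{th:intro-2}$]We begin with a general observation. Let $0<\delta\ls1/\sqrt n$ and $0\ls a\ls1/100$. Let $K\subseteq e^{\delta}\sqrt nB_2^n$ be a convex body with $0\in{\rm int}(K)$ and $\sigma(\{\rho_K<e^{-\delta}\sqrt n\})\ls a$. If $0\in{\rm int}(P)$, we integrate along the rays on which $|\ln(\rho_K/\sqrt n)|\ls\delta$. By \eqref{eq:radial} with $p=2$,
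\begin{equation}\label{eq:polar-gamma}\gamma_n(K\sd P)\gr c_2\,\delta\sqrt n\,\big(d_{\delta}(K,P)-a\big).\end{equation}
If $\delta=1/n$, the formula $|K\sd P|=|B_2^n|\int|\rho_K^n-\rho_P^n|\,d\sigma$ gives in the same way
\begin{equation}\label{eq:polar-vol}|K\sd P|\gr c_2\big(d_{\delta}(K,P)-a\big)|K|.\end{equation}
If $0\notin{\rm int}(P)$, then $P$ misses an open half-space bounded by a hyperplane through the origin. In that case $\gamma_n(K\setminus P)\gr c$, and also $|K\setminus P|\gr c|K|$ when $\delta=1/n$. Such $P$ may be ignored once $\epsilon_0$ is small. We distinguish two cases.

\smallskip
(i) Let $n^{-2}\ls\epsilon\ls\epsilon_0$. For the Gaussian measure take $R=\min\{n^{1/4},\sqrt{c_2\alpha/\epsilon}\,\}$. If $\epsilon_0$ is small, then $R\gr\epsilon^{-1/8}\gr R_0$. Let $K$ be the body of Proposition~\ref{prop:hard}. If $\gamma_n(K\sd P)\ls\epsilon$, then \eqref{eq:polar-gamma} with $a=\alpha$ gives $d_{\delta}(K,P)\ls2\alpha$. Hence
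$$\ln N\gr cn\ln R\gr\frac c8\,n\ln(1/\epsilon).$$
For the volume take $R=n^{1/4}$, so that $\delta=1/n$. If $|K\sd P|\ls\epsilon|K|$ and $\epsilon_0\ls c_2\alpha$, then \eqref{eq:polar-vol} gives $d_{\delta}(K,P)\ls2\alpha$. Hence
$$\ln N\gr\frac c4\,n\ln n\gr\frac c{12}\,n\ln(n/\epsilon).$$

(ii) Let $\epsilon\ls\min\{n^{-2},\epsilon_0\}$. Take $K=\sqrt nB_2^n$ and $a=0$, with $\delta=1/\sqrt n$ in \eqref{eq:polar-gamma} and $\delta=1/n$ in \eqref{eq:polar-vol}. Each of \eqref{eq:def-gamma} and \eqref{eq:def-vol} then implies $d_{\delta}(K,P)\ls\epsilon/c_2$. By Markov's inequality, Lemma~\ref{lem:ball} applies to $P/\sqrt n$ with $\tau=100\epsilon/c_2$. For small $\epsilon_0$ we have $Cn\tau\ls C_1\sqrt\epsilon\ls\epsilon^{1/3}$, and so $N+1\gr\frac12\epsilon^{-n/12}$. Since $\ln(n/\epsilon)\ls\frac32\ln(1/\epsilon)$ in this range, both lower bounds follow.\end{proof}

\begin{note*}The best exponents in Theorems~\ref{th:intro-1} and~\ref{th:intro-2} are not determined here. In particular, for fixed small $\epsilon$ and large $n$, we have shown that
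$$c\ls\frac{\ln N_{\rm vol}(n,\epsilon)}{n\ln n}\ls\frac14+o(1),$$
and we do not know whether this ratio tends to $\frac14$.
\end{note*}

\bigskip
\footnotesize

\medskip

\noindent{\bf Keywords:} polytopal approximation, Gaussian measure, log-concave measures, logarithmic Laplace transform, varentropy, random waves.

\smallskip

\noindent{\bf 2020 MSC:} Primary 52A27; Secondary 52A23, 60D05, 60E15.

\end{document}
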